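\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\I}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Limit laws for scalars and tracers in random flows with no-slip walls.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the smooth Kraichnan model of an incompressible random flow in a domain of dimension $d\geq 2$ with no-slip walls. We prove that a passive scalar, centered and multiplied by $\sqrt t$, converges in a negative Sobolev space to a random measure on the wall minus a uniform background. The limit is given by a boundary layer flow, and the diffusivity may be as large as $t^{-2}$. We also prove that, for almost every realization of the flow, the occupation measure of a tracer has $3/2$-stable fluctuations. We apply these results to the mix-norm and to Taylor dispersion in a channel. For this model, they establish the boundary layer description proposed by Lebedev and Turitsyn, and the L\'evy flights predicted by Venkataramani, Antonsen and Ott.
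\end{abstract}

\section{Introduction and main results.}\label{intro}

Let $D$ be a connected open subset of a flat torus ${\mathbb T}$ of dimension $d\geq2$, with smooth non-empty boundary and volume one. Up to a change of scale, this covers smooth bounded domains of $\R^d$, periodic channels and periodic porous media. Let $\sigma_1,\dots,\sigma_m$ be smooth divergence free vector fields on $\overline D$ which vanish on $\partial D$, and let $W$ be a Brownian motion in $\R^m$. In the model of Kraichnan (1968), a particle with molecular diffusivity $\kappa\geq0$ moves according to
\begin{equation}\label{sde}
dX_t=\sum_{k=1}^m\sigma_k(X_t)\circ dW^k_t+\sqrt{2\kappa}\,dB_t+n(X_t)\,d\ell_t\, .
\end{equation}
Here $B$ is a Brownian motion independent of $W$, and the last term is the normal reflection at the wall. If $\kappa=0$, there is no reflection, and $X_t^x=\Phi_t(x)$ is a flow of volume preserving diffeomorphisms with independent stationary increments (see Kunita (1990)).

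We write $\langle\cdot,\cdot\rangle$ for the scalar product of ${\mathbb L}^2$, and we set $\bar f=\int_Df(x)dx$ and $f^0=f-\bar f$. The scalar with initial value $\theta$ is defined by
$$
\langle\theta_t,\varphi\rangle=\int_D\theta(x)\,\E\big(\varphi(X^x_t)\,\big|\,W\big)\,dx\, .
$$
It solves $d\theta_t+\sum_k\sigma_k\cdot\nabla\theta_t\circ dW_t^k=\kappa\Delta\theta_t\,dt$, with the Neumann condition if $\kappa>0$. Its relaxation is measured by the random correlations
$$
C_t(\theta,\varphi)=\langle\theta_t,\varphi\rangle-\bar\theta\bar\varphi=C_t(\theta^0,\varphi^0)\, .
$$

Every point of the wall is a fixed point of the flow. To describe the motion nearby, let $r$ be a smooth function on $\overline D$, positive in $D$ and equal to the distance to $\partial D$ near $\partial D$. Denote by $(\xi,r)$, $\xi\in\partial D$, the normal coordinates. Incompressibility and the no-slip condition give
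\begin{equation}\label{wall}
\sigma_k=r\,\tau_k(\xi,r)\cdot\nabla_\xi+r^2g_k(\xi,r)\,\partial_r\, ,
\end{equation}
with $\tau_k,g_k$ smooth. The field $\tau_k(\xi)=\tau_k(\xi,0)$ is the wall shear, and $g_k(\xi)=g_k(\xi,0)=-\frac12\dv\tau_k(\xi)$. A particle at distance $\eps$ from the wall thus needs a time of order $\eps^{-2}$ to leave. Here is what is known, or expected, about this situation.

\begin{enumerate}
\item {\em Flows without walls.} On a closed manifold, Dolgopyat, Kaloshin and Koralov (2004) proved that a non-degenerate conservative stochastic flow mixes exponentially fast and satisfies the central limit theorem, for almost every $W$. Gess and Yaroslavtsev (2021) obtained mixing estimates which are uniform in $\kappa$. For velocities solving the stochastic Navier--Stokes equations on the torus, see Bedrossian, Blumenthal and Punshon-Smith (2022). With walls, Flandoli, Galeati and Luo (2021) studied the different regime of a noise of small spatial scale.

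\item {\em Decay of a scalar near a wall.} Chertkov and Lebedev (2003) and Lebedev and Turitsyn (2004) predicted that the scalar survives in a layer of width $t^{-1/2}$, until this width reaches $\kappa^{1/4}$, and that its statistics in the layer are universal. Their theory treats the wall as flat, and it takes for granted that the rest of the fluid is a perfectly mixed reservoir. It has been tested numerically by Salman and Haynes (2007), Boffetta, De Lillo and Mazzino (2009) and Chernykh and Lebedev (2009). The slowing down due to walls was observed in experiments by Gouillart et al.\ (2007).

\item {\em L\'evy flights.} Venkataramani, Antonsen and Ott (1997) attributed the L\'evy flights of tracers seen in a temporally irregular flow to sticking at the walls, and they predicted a variance growing like $t^{3/2}$.

\item {\em Intermittent maps.} A neutral fixed point of an interval map plays the part of a wall. For such maps, Sarig (2002) found the leading term of the correlations and Gou\"ezel (2004) proved stable limit laws. Dedecker, Dehling and Taqqu (2013) showed that the empirical process has a degenerate stable limit in a Hilbert space.
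\end{enumerate}

To our knowledge, the predictions of Items 2 and 3 have not been proved for a given realization of a random flow. This paper does so for the model \eqref{sde}. Throughout, we make the following assumption.

\medskip
\noindent{\bf (H)} There is a point $x_0\in D$ such that each of the following families, indexed by $k\in\{1,\dots,m\}$, spans the space in which it lies:
\begin{itemize}
\item[(H1)] $(\sigma_k(x),\sigma_k(x_0))\in\R^d\times\R^d$, for every $x\in D\setminus\{x_0\}$;
\item[(H2)] $(\nabla\sigma_k(x_0)e,\sigma_k(x_0))\in\R^d\times\R^d$, for every unit vector $e$;
\item[(H3)] $(\tau_k(\xi),g_k(\xi),\sigma_k(x_0))\in T_\xi\partial D\times\R\times\R^d$, for every $\xi\in\partial D$.
\end{itemize}
Any sufficiently rich noise satisfies (H); see Remark \ref{remH}. No symmetry of the domain or of the noise is required.

The limits are described by a diffusion on the half-cylinder $\cC=\partial D\times[0,\infty[$, whose points are denoted by $z=(\xi,y)$ and whose measure is $dz=d\xi\,dy$. Let
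$$
V_k=y\,\tau_k(\xi)\cdot\nabla_\xi+y^2g_k(\xi)\,\partial_y\, .
$$
Given $\kappa_0\geq0$ and a real Brownian motion $\beta$ independent of $W$, let $Z^z_u=(\xi_u,y_u)$ be the solution, started from $z$, of
\begin{equation}\label{layer}
dZ_u=\sum_{k=1}^mV_k(Z_u)\circ dW^k_u+\big(\sqrt{2\kappa_0}\,d\beta_u+d\ell_u\big)\partial_y\, ,
\end{equation}
reflected at $y=0$. It is defined up to the time $\zeta^z$ at which $y$ becomes infinite. Flat versions of this exploding flow are the model simulated by Chernykh and Lebedev (2009). Define a random measure $M$ on $\partial D\times\cC$ by
$$
M(f\otimes h)=\int_\cC f(\xi)\,\E\big(h(Z^z_1)\I_{\zeta^z>1}\,\big|\,W\big)\,dz\, ,
$$
and let $|M|$ be its total mass. When $\kappa_0=0$, $|M|$ is the volume of the set of points which have not exploded at time $1$. A function on $\overline D$ is viewed as a function on $\cC$ through its value at $\xi$. For $\theta\in C(\overline D)$, we then put
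$$
\Theta(\varphi)=M(\theta^0\otimes\varphi^0)\, .
$$
Thus $\Theta$ is a signed measure on the wall, minus the multiple of $\I_D$ which has the same mass. Let $H^{-s}$ be the Sobolev space on ${\mathbb T}$, functions on $D$ being extended by $0$.

For the scalar, our result is the following.

\begin{thm}\label{scalar}
For every $\kappa_0\geq 0$, $\E|M|^2<\infty$. Let $\theta\in C(\overline D)$. Let $t\to\infty$, and let $\kappa=\kappa(t)\geq0$ be such that $\kappa t^2\to\kappa_0$. Denote by $M^{(t)}$ and $\Theta^{(t)}$ the copies of $M$ and $\Theta$ built from the Brownian motion $W^{(t)}_u=t^{-1/2}W_{tu}$.
\begin{enumerate}
\item For any $s>(2d+3)/10$,
$$
\E\big\|\sqrt t\,(\theta_t-\bar\theta)-\Theta^{(t)}\big\|_{H^{-s}}^2\longrightarrow0\, .
$$
In particular, $\sqrt t\,(\theta_t-\bar\theta)$ converges in distribution in $H^{-s}$ to $\Theta$.
\item For any continuous $h$ with compact support in $\cC$,
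$$
\sqrt t\int_D(\theta_t-\bar\theta)\,h(\xi,\sqrt t\,r)\,dx-M^{(t)}(\theta^0\otimes h)\longrightarrow0\quad\text{in ${\mathbb L}^2(\Pb)$.}
$$
\item Let $\kappa_0=0$. Then the random variable $|M|$ is unbounded. Moreover $\E\,\Theta(\theta)>0$, unless $\theta=\bar\theta$ on $\partial D$, in which case $\Theta=0$.
\end{enumerate}
\end{thm}

\begin{rem}
Item 2 justifies the reservoir hypothesis: in the layer, the scalar evolves as if the fluid leaving towards $y=\infty$ were lost, and the fluid coming back carried the value $\bar\theta$. By Item 3, the constant in front of $t^{-1/2}$ does not self-average, so it cannot be found from the equation for $\E\theta_t$.
\end{rem}

\begin{rem}\label{remH}
Let $\mathsf J(\xi,r)$ be the density of the volume in normal coordinates. Let $\alpha$ be smooth, with small support, and equal to $r^2/2$ near $0$. For any tangent field $\tau$ on $\partial D$, the field $\mathsf J^{-1}(\alpha'(r)\tau\cdot\nabla_\xi-\alpha(r)\dv\tau\,\partial_r)$ is divergence free and has wall shear $\tau$. The values $\tau(\xi)$ and $\dv\tau(\xi)$ can be prescribed independently. A divergence free field supported in a small ball can have any value, and any trace free derivative, at the center. So each single condition in (H) is met by finitely many fields. These conditions are open, and (H2) and (H3) imply (H1) for nearby $x$. By compactness, finitely many fields satisfy (H). The assumption persists if one adds fields, or if one makes a small $C^2$ perturbation among divergence free no-slip fields.
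\end{rem}

We turn to tracers, with $\kappa=\kappa_0=0$. The centered occupation measure of the tracer started from $x$ is
$$
S_t(x)=\int_0^t\big(\delta_{\Phi_u(x)}-\I_D\big)\,du\, ,
$$
an element of $H^{-s}$ for $s>d/2$. For a real function $f\in C(\overline D)$, let
\begin{equation}\label{Psi}
\Psi(f)=i\int_\cC f^0(\xi)\Big(\E\exp\Big(i\int_0^{\zeta^z}f^0(\xi_u)\,du\Big)-1\Big)\,dz\, .
\end{equation}
We shall see that this integral converges absolutely. In the next theorem the flow is frozen, and only the starting point is random.

\begin{thm}\label{tracer}
Let $\kappa=0$ and $s>d/2$.
\begin{enumerate}
\item For almost every $W$ and every probability density $\rho$ on $D$, the law of $t^{-2/3}S_t$ under $\rho(x)dx$ converges weakly in $H^{-s}$, as $t\to\infty$. The limit is the strictly $3/2$-stable law with characteristic functional $\exp\Psi(f)$, $f\in H^s$.
\item For $f$ H\"older continuous, $\mathrm{Re}\,\Psi(f)<0$, unless $f=\bar f$ on $\partial D$, in which case $\Psi(f)=0$.
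\end{enumerate}
\end{thm}

\begin{rem}
Like the limit in Dedecker, Dehling and Taqqu (2013), this limit is degenerate: it only depends on the values of $f^0$ on the set of fixed points. After averaging over $W$, $S_t(f)$ is an additive functional of a reversible diffusion. Stable limits for such functionals were obtained by B\'ethencourt (2021) in dimension one, and by Fournier and Tardif (2020) for a class of multidimensional diffusions. The main point of Theorem \ref{tracer} is that it holds for a fixed $W$, although $W$ drives all the tracers at once.
\end{rem}

\begin{rem}
We only treat velocities which are white in time. We do not study the ${\mathbb L}^2$ norm of the scalar, the regime $\kappa t^2\to\infty$, or the anomalous exponents proposed by Chernykh and Lebedev (2009).
\end{rem}

Both theorems rest on a Hardy--Poincar\'e inequality for the motion of two particles, restricted to functions with null marginals. It is proved in the appendix. Poincar\'e type inequalities for the two-point motion have been used in the absence of walls by Rowan (2024), Luo, Tang and Zhao (2024) and Navarro-Fern\'andez and Seis (2025). In Section \ref{ext} we add a mean flow along a channel, as needed in Section \ref{taylor}.

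\section{Application to the mix-norm and to the mean profile.}\label{mix}

In this section $\kappa t^2\to0$, and
$$
c_0=\E|M|=\int_\cC\Pb(\zeta^z>1)\,dz\in\,]0,\infty[\, .
$$
Mixing is usually quantified by the norm of $H^{-1}$. Since $(2d+3)/10<1$ for $d\leq3$, Theorem \ref{scalar} gives at once:

\begin{cor}\label{cormix}
Let $\theta,\varphi\in C(\overline D)$.
\begin{enumerate}
\item If $d\in\{2,3\}$, then $\sqrt t\,\|\theta_t-\bar\theta\|_{H^{-1}}$ converges in distribution to $\|\Theta\|_{H^{-1}}$, and the second moments converge.
\item If $\theta^0$ and $\varphi^0$ take constant values $\theta_*$ and $\varphi_*$ on $\partial D$, then $\sqrt t\,C_t(\theta,\varphi)$ converges in distribution to $\theta_*\varphi_*|M|$, and its mean converges to $c_0\theta_*\varphi_*$.
\end{enumerate}
\end{cor}

(For $\varphi$ merely continuous, see Step 3 of Section \ref{pfscalar}.) Say that the wall is {\em homogeneous} if $\mu=\frac12\sum_kg_k^2$ is constant on each component of $\partial D$ and $\dv\sum_kg_k\tau_k=0$. We then recover the profile of Lebedev and Turitsyn (2004).

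\begin{cor}\label{corLT}
If the wall is homogeneous, then $c_0=\int_{\partial D}(\pi\mu)^{-1/2}d\xi$. If moreover $\theta^0=\theta_*$ on $\partial D$, then $\E\theta_t(\xi,y/\sqrt t)-\bar\theta$ converges, against functions of $C_c(\cC)$, to
$$
\theta_*\Big(\mathrm{erf}(q)-\frac{2q}{\sqrt\pi}\,e^{-q^2}\Big)\, ,\qquad q=\frac1{2y\sqrt\mu}\, .
$$
\end{cor}

\noindent{\em Proof.} Since $\dv\tau_k=-2g_k$, we have $\sum_k\tau_k\cdot\nabla g_k=4\mu$. Hence $y_u$ is an autonomous diffusion with generator $\mu\,\partial_y\,y^4\partial_y$, and $1/y_u$ is a Bessel process of dimension $-1$ run at speed $2\mu$. Therefore $\zeta^z$ is distributed as $1/(4\mu y^2\Gamma)$, where $\Gamma$ has the Gamma law of parameter $3/2$ (see G\"oing-Jaeschke and Yor (2003)). It follows that $\Pb(\zeta^z>1)=\Pb(\Gamma<q^2)$, which is the expression in brackets. Its integral in $y$ is $\E(4\mu\Gamma)^{-1/2}=(\pi\mu)^{-1/2}$.

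By \eqref{step1} below and the reversibility of \eqref{sde}, the form $\int h'(z)\E(h(Z^z_1)\I_{\zeta^z>1})dz$ is symmetric in $h,h'\in C_c(\cC)$. Letting $h'$ increase to $1$, we get $\E M(1\otimes h)=\int h(z)\Pb(\zeta^z>1)dz$. We conclude by Item 2 of Theorem \ref{scalar}. \qed

\section{Application to Taylor dispersion in a channel.}\label{taylor}

Let $D=(\R/{\mathbb Z})^{d-1}\times\,]0,1[$ and $\kappa=0$. Assume that the covariance $\sum_k\sigma_k(x)\otimes\sigma_k(x')$ is invariant under horizontal translations. This is compatible with (H): truncate the horizontal Fourier series of the fields in Remark \ref{remH}, and keep the real and imaginary parts of each mode. Both walls are then homogeneous, with constants $\mu_0$ and $\mu_1$. We add a mean flow, for instance the Poiseuille flow:
\begin{equation}\label{channel}
dX_t=U(X^d_t)\,e_1\,dt+\sum_k\sigma_k(X_t)\circ dW_t^k\, ,
\end{equation}
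where $U$ is smooth, $U(0)=U(1)=0$ and $\overline U=\int_0^1U\neq0$. Lift $X$ to $\R^{d-1}\times\,]0,1[$, and let $\Delta_t=X^1_t-X^1_0-\overline Ut$.

\begin{cor}\label{cortaylor}
Let $A=\mu_0^{-1/2}+\mu_1^{-1/2}$.
\begin{enumerate}
\item For almost every $W$ and every initial density $\rho$, $t^{-2/3}\Delta_t$ converges in distribution to the totally skewed stable law with characteristic function
$$
\lambda\mapsto\exp\big(A\,(i\overline U\lambda)^{3/2}\big)\qquad\text{(principal branch).}
$$
\item If $X_0$ is uniform and independent of $W$, then $\displaystyle\E\Delta_t^2\sim\frac{8A\overline U^2}{3\sqrt\pi}\,t^{3/2}$.
\end{enumerate}
\end{cor}

\noindent{\em Proof.} The matrix $\mathsf a=\frac12\sum_k\sigma_k\otimes\sigma_k$ depends only on $x_d$. By It\^o's formula,
$$
\Delta_t=\int_0^tf(X^d_u)\,du+\mathsf M_t\, ,\qquad f=U-\overline U+\mathsf a_{1d}'\, ,
$$
where $\mathsf M$ is a martingale with bracket $O(t)$. By \eqref{wall}, $\bar f=0$ and $f=-\overline U$ on the walls. By Doob's inequality, the variables $N^{-2/3}\int_D\sup_{t\leq2N}|\mathsf M_t|\,dx$, $N=2^k$, have summable expectations. So $\mathsf M$ is negligible for almost every $W$, and Theorem \ref{extthm} applies to the first term.

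If $f^0$ equals a constant $c$ on the walls, \eqref{Psi} and \eqref{tail} below give
$$
\Psi(f)=(ic)^2\lim_{\delta\downarrow0}\int_0^\infty e^{(ic-\delta)u}\,c_0u^{-1/2}du=c_0\sqrt\pi\,(-ic)^{3/2}\, .
$$
Since $c_0\sqrt\pi=A$, Item 1 follows with $c=-\overline U\lambda$. The law of $X^d$ does not depend on $U$. So Corollary \ref{cormix} gives $\E f(X^d_0)f(X^d_u)\sim c_0\overline U^2u^{-1/2}$, and Item 2 follows by integration. \qed

\section{Proof of Theorems \ref{scalar} and \ref{tracer}}

We identify vector fields with first order operators, and we set $L=\frac12\sum_k\sigma_k^2$ and $L_0=\frac12\sum_kV_k^2$. We always assume that $\kappa t^2\leq\kappa_1$ for a fixed $\kappa_1$. Constants $c,C>0$ may depend on $\kappa_1$, but not on $t$ or $\kappa$.

\subsection{Some general facts}\label{facts}

\begin{enumerate}
\item Let $P_t$ be the semigroup of \eqref{sde}. Let $Q_t$ be the semigroup of two particles with the same $W$ and independent $B$'s. The fields $\tilde\sigma_k=\sigma_k(x)\cdot\nabla_x+\sigma_k(x')\cdot\nabla_{x'}$ are divergence free and tangent to the boundary of $D\times D$. Put
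$$
\cE_1(f)=\frac12\sum_k\int|\sigma_kf|^2\, ,\qquad\cE(F)=\frac12\sum_k\iint|\tilde\sigma_kF|^2\, .
$$
Then $P_t$ and $Q_t$ are the symmetric Markov semigroups associated with the closures of $\cE_1(f)+\kappa\int|\nabla f|^2$ and $\cE(F)+\kappa\iint|\nabla F|^2$, defined on functions which are smooth up to the boundary. (If $\kappa=0$, such functions are preserved by the flow and form a core. If $\kappa>0$, the normal and conormal directions agree, because the $\sigma_k$ vanish on $\partial D$.) We have $\E\theta_t=P_t\theta$ and $\E(\theta_t\otimes\theta_t)=Q_t(\theta\otimes\theta)$. Hence
\begin{equation}\label{second}
\E\,C_t(\theta,\varphi)^2=\big\langle Q_{t/2}(\theta^0\otimes\theta^0),\,Q_{t/2}(\varphi^0\otimes\varphi^0)\big\rangle\, .
\end{equation}
Say that $F$ has {\em null marginals} if it is orthogonal to all functions of $x$ alone and to all functions of $x'$ alone. Since $Q_t$ is symmetric and preserves these two classes, it preserves null marginals.

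\item Let $R=\max(r(x),r(x'))$, $\varrho_j=2^{-j}\max r$ and $F_j=F\I_{\varrho_{j+1}<R\leq\varrho_j}$. Proposition \ref{decay} of the appendix states that, for every $p\in\,]5/3,\infty[$, there is $b>1/p$ such that
\begin{equation}\label{shell}
\|Q_tF\|_p\leq C\sum_{j\geq0}\min\big(1,(t\varrho_j^2)^{-b}\big)\|F_j\|_p
\end{equation}
for all $F\in{\mathbb L}^p$ with null marginals. Summing two geometric series, we get
\begin{equation}\label{morrey}
\|Q_tF\|_p\leq Ct^{-1/p}[F]_p\, ,\qquad[F]_p=\sup_j\varrho_j^{-2/p}\|F_j\|_p\leq C\|F\|_\infty\, .
\end{equation}
Together with \eqref{second}, this yields, for all bounded measurable $\theta$ and $\varphi$,
\begin{equation}\label{corr}
\|C_t(\theta,\varphi)\|_{{\mathbb L}^2(\Pb)}\leq C(1+t)^{-1/2}\|\theta\|_\infty\|\varphi\|_\infty\, .
\end{equation}
Now let $\eps=t^{-1/2}$ and $\Lambda\geq1$. Suppose that $|\theta|,|\varphi|\leq1$ and that $\theta$ vanishes on $\{r\leq\Lambda\eps\}$. Then $\theta^0\otimes\theta^0=\bar\theta^2$ on $\{R\leq\Lambda\eps\}$, and \eqref{shell} with $p=2$ gives $\|Q_{t/2}(\theta^0\otimes\theta^0)\|_2\leq C\eps(\bar\theta^2+\Lambda^{1-2b})$. So, with $\gamma=b-1/2>0$,
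\begin{equation}\label{outer}
\|C_t(\theta,\varphi)\|_{{\mathbb L}^2(\Pb)}=\|C_t(\varphi,\theta)\|_{{\mathbb L}^2(\Pb)}\leq C\eps\big(|\bar\theta|+\Lambda^{-\gamma}\big)\, .
\end{equation}

\item For $(2d+3)/10<s<d/2$, one has
\begin{equation}\label{sob}
\E\|\theta_t-\bar\theta\|^2_{H^{-s}}\leq Ct^{-1}\|\theta\|_\infty^2\, .
\end{equation}
Indeed, the kernel $K$ of $(1-\Delta)^{-s}$ on ${\mathbb T}$ is bounded by $C|x-x'|^{2s-d}$. Choose $p\in\,]5/3,2[$ with $(d-2s)p<d-1$. The intersection of $\{r\leq\varrho\}$ with a ball of radius $u$ has volume at most $C\varrho u^{d-1}$. Hence $\iint_{R\leq\varrho}|K|^p\leq C\varrho^2$, that is $[K]_p<\infty$. The marginals of $K$ on $D\times D$ are bounded. Subtracting them, we obtain $K^0$ with null marginals and $[K^0]_p<\infty$. The left-hand side of \eqref{sob} equals $\langle Q_{t/2}K^0,Q_{t/2}(\theta^0\otimes\theta^0)\rangle$. We conclude by H\"older's inequality, and by \eqref{morrey} for $p$ and its conjugate.

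\item Let $\Pi_J$ be the projection on the first $J$ trigonometric functions. Following Dedecker, Dehling and Taqqu (2013), we prove convergence in a Hilbert space in two stages. We first identify the limit of $\Pi_JY_n$ for each $J$. We then check that
\begin{equation}\label{tight}
\lim_{J\to\infty}\limsup_{n\to\infty}\Pb(\|Y_n-\Pi_JY_n\|>\delta)=0\quad\text{for all $\delta>0$.}
\end{equation}
These two properties imply that $(Y_n)$ is tight and has a single limit point in distribution.
\end{enumerate}

\subsection{Proof of Theorem \ref{scalar}.}\label{pfscalar}

Let $\eps=t^{-1/2}$, and for $h\in C_c(\cC)$ let $h_\eps(x)=h(\xi,r/\eps)$.

\medskip\noindent{\em Step 1.} We claim that, for $h,h'\in C_c(\cC)$,
\begin{equation}\label{step1}
\eps^{-1}\langle(h'_\eps)_t,h_\eps\rangle-\int_\cC h'(z)\,\E\big(h(Z_1^z)\I_{\zeta^z>1}\,\big|\,W^{(t)}\big)dz\longrightarrow0\quad\text{in ${\mathbb L}^2(\Pb)$,}
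\end{equation}
where $Z$ is driven by $W^{(t)}$.

Fix $z=(\xi,y)$ with $y>0$. Start $X$ from $(\xi,\eps y)$, and put $Z^\eps_u=(\xi(X_{tu}),r(X_{tu})/\eps)$. Let $\beta_u=\eps\int_0^{tu}\nabla r(X)\cdot dB$, where $\nabla r$ is replaced by a fixed unit vector away from the wall. By L\'evy's theorem, $\beta$ is a Brownian motion independent of $W$, and we use it in \eqref{layer}. By \eqref{wall} and It\^o's formula, $Z^\eps$ solves \eqref{layer} with $\kappa t^2$ in place of $\kappa_0$, up to drift and diffusion coefficients which are $O(\eps)$ at bounded heights. The Skorokhod map of the half-line is Lipschitz for the uniform norm. So the Burkholder and Gronwall inequalities show that, for fixed $\Lambda'>y$, the distance between $Z^\eps$ and $Z$ tends to $0$ in probability, uniformly on $[0,1]$ until one of them reaches the height $\Lambda'+2$.

Let $\mathsf A$ be the event that $y_u<\Lambda'+1$ on $[0,1]$. On $\mathsf A$, $h_\eps(X_t)-h(Z_1)$ tends to $0$ in probability. Outside $\mathsf A$, except on an event of vanishing probability, $r(X)$ reaches $\Lambda'\eps$ before time $t$. Fix $a\in\,]2,3[$, and let $w_\eps$ be the weight of \eqref{weps}. By It\^o's formula and Gronwall's lemma, $\E_xw_\eps(X_u)\leq C(w_\eps(x)+t)$ for $u\leq t$. On the support of $h_\eps$ we have $w_\eps\geq c_h\eps^{-a}$. So a particle started at distance $\Lambda'\eps$ from the wall is in this support, at a given time $u\leq t$, with probability at most $C_h(\Lambda'^{-a}+\eps^{a-2})$. By the strong Markov property,
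$$
\limsup_{t\to\infty}\E\big|h_\eps(X_t)-h(Z_1)\I_{\zeta>1}\big|\leq C_h\big(\Lambda'^{-a}+\Pb(\mathsf A^c,\ \zeta>1)\big)\, .
$$
The right-hand side tends to $0$ as $\Lambda'\to\infty$. Integrating against $h'(z)\mathsf J(\xi,\eps y)dz$, we get \eqref{step1} in ${\mathbb L}^1(\Pb)$. Both terms are bounded, so it holds in ${\mathbb L}^2(\Pb)$.

\medskip\noindent{\em Step 2.} Let $\eta$ be continuous and non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty[$. Take $h=h'=\eta(y/\Lambda)$ in \eqref{step1}. The first term equals $\eps^{-1}C_t(h_\eps,h_\eps)+O(\Lambda^2\eps)$. By \eqref{corr}, the integral in \eqref{step1} is thus bounded in ${\mathbb L}^2(\Pb)$ uniformly in $\Lambda$. By monotone convergence, $\E|M|^2<\infty$.

\medskip\noindent{\em Step 3.} Let $\theta,\varphi\in C(\overline D)$ be centered and bounded by $1$. Put $\theta^\Lambda=\theta\,\eta(r/\Lambda\eps)$, and define $\varphi^\Lambda$ likewise. The functions $\theta-\theta^\Lambda$ and $\varphi-\varphi^\Lambda$ vanish on $\{r\leq\Lambda\eps\}$, and their means are $O(\Lambda\eps)$. Since
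$$
C_t(\theta,\varphi)-C_t(\theta^\Lambda,\varphi^\Lambda)=C_t(\theta-\theta^\Lambda,\varphi)+C_t(\theta^\Lambda,\varphi-\varphi^\Lambda)\, ,
$$
we infer from \eqref{outer} that
$$
\limsup_{t\to\infty}\eps^{-1}\big\|C_t(\theta,\varphi)-\langle(\theta^\Lambda)_t,\varphi^\Lambda\rangle\big\|_{{\mathbb L}^2(\Pb)}\leq C\Lambda^{-\gamma}\, .
$$
Let $h'=\theta(\xi)\eta(y/\Lambda)$ and $h=\varphi(\xi)\eta(y/\Lambda)$. Then $\theta^\Lambda-h'_\eps$ and $\varphi^\Lambda-h_\eps$ are $o(\eps)$ in ${\mathbb L}^1(D)$, so that \eqref{step1} applies. By Step 2, the integral in \eqref{step1} converges in ${\mathbb L}^2(\Pb)$ to $M^{(t)}(\theta\otimes\varphi)$ as $\Lambda\to\infty$, at a rate which does not depend on $t$. Hence
\begin{equation}\label{fidi}
\sqrt t\,C_t(\theta,\varphi)-\Theta^{(t)}(\varphi)\longrightarrow0\quad\text{in ${\mathbb L}^2(\Pb)$.}
\end{equation}
Item 2 is proved in the same way, truncating $\theta$ only.

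Choose $s'$ with $(2d+3)/10<s'<\min(s,d/2)$. By \eqref{sob}, \eqref{fidi} and Fatou's lemma, $\E\|\Theta\|^2_{H^{-s'}}<\infty$. So the difference in Item 1 is bounded in ${\mathbb L}^2(\Pb;H^{-s'})$. The norm of $1-\Pi_J$ from $H^{-s'}$ to $H^{-s}$ tends to $0$, and the projection by $\Pi_J$ is handled by \eqref{fidi}. This proves Item 1.

\medskip\noindent{\em Step 4.} Let $\kappa_0=0$. We use the approximate continuity theorem of Stroock and Varadhan (Ikeda and Watanabe (1989), Chapter VI, Theorem 8.2). For a Stratonovich equation without drift and with smooth compactly supported coefficients, it states that the solution, conditioned on $\sup_{u\leq1}|W_u|<\delta$, converges in probability as $\delta\to0$, uniformly on $[0,1]$, to its starting point. After cutting off the $V_k$, we see that the conditional probability of $\{\zeta^z>1\}$ tends to $1$ for every $z$. By Fatou's lemma, the conditional mean of $|M|$ tends to infinity. So $|M|$ is unbounded.

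Finally, \eqref{fidi} with $\kappa=0$ gives $\E\,\Theta(\theta)=\lim\sqrt t\,\|P_{t/2}\theta^0\|_2^2$. The $V_k$ vanish at $y=0$. So the coupling of Step 1 shows that $\limsup_t|P_{t/2}\theta^0(\xi,\eps y)-\theta^0(\xi)|$ tends to $0$ with $y$, uniformly in $\xi$. By Fatou's lemma, $\E\,\Theta(\theta)>0$ if $\theta^0$ does not vanish identically on $\partial D$. \qed

\subsection{Proof of Theorem \ref{tracer}.}\label{pftracer}

Here $\kappa=\kappa_0=0$. If $Z$ starts from $(\xi,y)$, then $(\xi_{c^2u},c\,y_{c^2u})$ is distributed as the process started from $(\xi,cy)$. It follows that
\begin{equation}\label{tail}
\int_\cC\Pb(\zeta^z>u)\,dz=c_0u^{-1/2}\, .
\end{equation}
In particular, $\zeta^z$ is almost surely finite for almost every $z$. Bounding the bracket in \eqref{Psi} by $\min(2,\|f^0\|_\infty\E\zeta^z)$ would be too crude, and we bound it by $\E\min(2,\|f^0\|_\infty\zeta^z)$. By \eqref{tail}, the integral \eqref{Psi} converges absolutely, $\Psi$ is continuous on $C(\overline D)$, and
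\begin{equation}\label{homog}
|\Psi(f)|\leq C\|f\|_\infty^{3/2}\, ,\qquad\Psi(\lambda f)=\lambda^{3/2}\Psi(f)\quad(\lambda>0)\, ,
\end{equation}
the equality coming from the scaling property.

In Steps 1 and 2, $f$ is real, H\"older continuous and centered, $\|f\|_*=1+\|f\|_\infty$, and $\rho$ is a bounded density. Put
$$
A_{N,t}(f,\rho)=\int_D\rho\,\exp\big(iN^{-2/3}S_t(f)\big)\,dx\, .
$$

\medskip\noindent{\em Step 1: removing the dependence on $W$.} Let $T=N^{3/4}$ and $G=N^{3/5}$, with $N$ large. We claim that there is a deterministic $q_N=q_N(f)$, with $|q_N|\leq1$ and $|1-q_N|\leq C\|f\|_*^2N^{-5/24}$, such that for every $u_0\geq1$
\begin{equation}\label{block}
\E\sup_{t\leq u_0N}\big|A_{N,t}(f,\rho)-q_N^{[t/T]}\big|\leq C_{u_0}\|\rho\|_\infty\|f\|_*^4N^{-1/24}\, .
\end{equation}
We use Bernstein's blocks. Cut each interval $I_j=[(j-1)T,jT]$ into a gap of length $G$ followed by a block. Only $j\leq j_*=[u_0N/T]+1=O(N^{1/4})$ matters. For $I\subset\R_+$, let
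$$
\cV(I)=\int_I\int_I|\langle f\circ\Phi_u,f\circ\Phi_v\rangle|\,du\,dv\, .
$$
This dominates the squared ${\mathbb L}^2(D)$ norm of $\int_{I'}f\circ\Phi_u\,du$, for all $I'\subset I$. By \eqref{corr},
$$
\|\cV(I)\|_{{\mathbb L}^2(\Pb)}\leq C\|f\|_*^2\int_I\int_I(1+|u-v|)^{-1/2}du\,dv\, .
$$
For $I=I_j$, the last integral is $O(N^{9/8})$. Hence $\|\max_{j\leq j_*}\cV(I_j)\|_{{\mathbb L}^2(\Pb)}\leq C\|f\|_*^2N^{5/4}$. For the union of the gaps, it is $O(j_*G^{3/2}+j_*^{3/2}G^2T^{-1/2})=O(N^{6/5})$. So deleting the gaps and the last incomplete interval from $S_t$ causes an error within the bound \eqref{block}. It remains to study
$$
a_j=\int_D\rho\prod_{l\leq j}\mathsf e_l\,dx\, ,\qquad\mathsf e_l=\exp\Big(iN^{-2/3}\int_{\text{block }l}f\circ\Phi_u\,du\Big)\, .
$$
Let $Y_j=\int_D\mathsf e_j\,dx$. Since the flow preserves the volume, $Y_j$ only depends on the increments of $W$ in block $j$. So the $Y_j$ are independent and identically distributed, and we set $q_N=\E Y_1$. The linear term of the exponential has integral $0$. Therefore $|1-Y_j|\leq N^{-4/3}\cV(I_j)$, and
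$$
\|1-Y_j\|_{{\mathbb L}^2(\Pb)}\leq C\|f\|_*^2N^{-5/24}\, .
$$

The difference $a_j-a_{j-1}Y_j$ is the correlation $C_G$, for the flow in gap $j$, of the two functions
$$
\Big(\rho\prod_{l<j}\mathsf e_l\Big)\circ\Phi^{-1}_{(j-1)T}\qquad\text{and}\qquad\mathsf e_j\circ\Phi^{-1}_{(j-1)T+G}\, .
$$
They are bounded, and they are independent of the increments of $W$ in that gap. We apply \eqref{corr} conditionally, to their real and imaginary parts. Since $|Y_j|\leq1$, we get
$$
\E\max_{j\leq j_*}|a_j-Y_1\cdots Y_j|\leq C\|\rho\|_\infty\,j_*G^{-1/2}\leq C\|\rho\|_\infty N^{-1/20}\, .
$$
Finally, $\mathsf D_j=\sum_{l\leq j}(Y_l-q_N)Y_1\cdots Y_{l-1}$ is a martingale, and
$$
Y_1\cdots Y_j-q_N^j=\sum_{l\leq j}q_N^{j-l}(\mathsf D_l-\mathsf D_{l-1})\, .
$$
By Abel summation, this is at most $(1+j_*|1-q_N|)\max_{l\leq j_*}|\mathsf D_l|$ in modulus. The first factor is $O(\|f\|_*^2N^{1/24})$. By Doob's inequality, the mean of the second is $O(\|f\|_*^2N^{-1/12})$. This proves \eqref{block}.

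\medskip\noindent{\em Step 2: the averaged limit.} Let $\Psi_N=(N/T)\log q_N$, so that $\mathrm{Re}\,\Psi_N\leq0$. We show that
\begin{equation}\label{PsiN}
\Psi_N\longrightarrow\Psi(f)\, .
\end{equation}
We use a resolvent argument of the kind used for fractional diffusion limits of kinetic equations (see Mellet, Mischler and Mouhot (2011) and Lebeau and Puel (2019)). Let $\eps=N^{-1/3}$ and
$$
v_\eps(x)=\int_0^\infty e^{-u}\,\E\exp\Big(i\eps^2\int_0^{uN}f(X^x_{u'})\,du'\Big)du\, .
$$
By \eqref{block} with $\rho=1$,
\begin{equation}\label{laplace}
\int_Dv_\eps=\frac1{1-\Psi_N}+o(1)\, .
\end{equation}
We have $|v_\eps|\leq1$. By the Feynman--Kac formula, $v_\eps$ belongs to the ${\mathbb L}^2$ domain of $L$, and
\begin{equation}\label{res}
\eps^{-2}Lv_\eps+ifv_\eps=\eps(v_\eps-1)\, .
\end{equation}
Multiplying by the complex conjugate of $v_\eps$ and integrating gives $\cE_1(v_\eps)=\eps^3(\mathrm{Re}\int v_\eps-\|v_\eps\|_2^2)$. By \eqref{hp1}, there are constants $c_\eps$, with $|c_\eps|\leq1$, such that
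\begin{equation}\label{energy}
\int_Dr^2|v_\eps-c_\eps|^2\leq C\eps^3\Big(\mathrm{Re}\int v_\eps-\|v_\eps\|_2^2\Big)\leq C\eps^3\, .
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{L1}
\int_{r>\Lambda\eps}|v_\eps-c_\eps|\leq C\eps\Lambda^{-1/2}\, ,\qquad\text{and hence}\qquad\int_D|v_\eps-c_\eps|\leq C\eps\, .
\end{equation}

Along a subsequence, $c_\eps\to c_*$, and $v_\eps(\xi,\eps y)-c_\eps$ converges weak-$*$ on compact subsets of $\cC$ to a bounded function $\omega$. By \eqref{energy}, $\int y^2|\omega|^2dz\leq C$. By \eqref{res}, in the sense of distributions on $\{y>0\}$,
\begin{equation}\label{cone}
L_0\omega+if(\xi)(\omega+c_*)=0\, .
\end{equation}
The operator $L_0$ is elliptic by (H3), so $\omega$ is $C^2$ on $\{y>0\}$. For $Y\geq1$, the function $\omega(\xi,Yy)$ has ${\mathbb L}^2$ norm $O(Y^{-3/2})$ on $\{1/2\leq y\leq2\}$, and its image by $L_0$ is $O(Y^{-2})$. By interior estimates, $\omega\to0$ uniformly as $y\to\infty$.

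The process $Z$ does not reach $\{y=0\}$, where the $V_k$ vanish. So $(\omega(Z_u)+c_*)\exp(i\int_0^uf(\xi_{u'})du')$ is a bounded local martingale on $[0,\zeta[$. Letting $u\uparrow\zeta$, we obtain, for almost every $z$,
$$
\omega(z)=c_*\Big(\E\exp\Big(i\int_0^{\zeta^z}f(\xi_u)du\Big)-1\Big)\, .
$$
Now integrate \eqref{res} over $D$. Since $\bar f=0$, this gives $\int v_\eps-1=i\eps^{-1}\int f(v_\eps-c_\eps)$. By \eqref{L1} we may pass to the limit, and
$$
c_*-1=i\int_\cC f\omega\,dz=c_*\Psi(f)\, .
$$
Thus $c_*=1/(1-\Psi(f))$ for every subsequence, and \eqref{PsiN} follows from \eqref{laplace} and \eqref{L1}.

In particular $\mathrm{Re}\,\Psi(f)\leq0$. If equality holds, then $\mathrm{Re}\,c_*=|c_*|^2$, and the first inequality in \eqref{energy} forces $\omega=0$. As $c_*\neq0$, \eqref{cone} shows that $f=0$ on $\partial D$. This proves Item 2.

\medskip\noindent{\em Step 3: convergence in $H^{-s}$.} Let $(e_j)$ be the real trigonometric orthonormal basis of $H^s$. Let $(\gamma_j)$ be standard Gaussian variables, independent of each other and of $W$, and put
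$$
f_J=\sum_{j\leq J}\gamma_je_j\, ,\qquad f^J=\sum_{j>J}\gamma_je_j\, .
$$
For $0<s'<s-d/2$, the series $\sum_j\|(1-\Delta)^{s'/2}e_j\|_\infty^2$ converges. By the Sobolev embedding with a large integrability exponent, $f^J$ is almost surely H\"older continuous, and $\E_\gamma\|f^J\|_\infty^4$ is finite and tends to $0$.

Let $\rho$ range over a countable set of bounded densities which is dense among all densities in ${\mathbb L}^1$. Let $f$ be any of the countably many random functions $f_J$ and $lf^J$, with $J,l\in{\mathbb N}$. We apply \eqref{block} to $f^0$, integrate in $\gamma$, and sum over $N=2^k$. Using Fubini's theorem and \eqref{PsiN}, we find that for almost every $W$ and then almost every $\gamma$,
\begin{equation}\label{as}
\sup_{t\leq2N}\big|A_{N,t}(f,\rho)-\exp\big(\tfrac tN\Psi(f)\big)\big|\longrightarrow0\qquad(N=2^k\to\infty)\, .
\end{equation}

Fix such a $W$. Let $t_n\to\infty$, and let $N_n$ be a power of $2$ with $t_n/N_n\in[1,2]$. Passing to a subsequence, assume that $t_n/N_n\to u$. Consider $\Sigma_n=N_n^{-2/3}S_{t_n}$ under $\rho(x)dx$. By \eqref{as} for $f_J$, the characteristic function of $(\Sigma_n(e_j))_{j\leq J}$ converges almost everywhere on $\R^J$ to the continuous function $\exp(u\Psi(\sum\lambda_je_j))$. So this vector converges in distribution. Averaging \eqref{as} for $lf^J$ over $\gamma$, we get
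$$
\int_D\rho\,\exp\Big(-\frac{l^2}2\|\Sigma_n-\Pi_J\Sigma_n\|^2_{H^{-s}}\Big)dx\longrightarrow\E_\gamma\exp\big(u\Psi(lf^J)\big)\, .
$$
By \eqref{homog}, the right-hand side tends to $1$ as $J\to\infty$, for every $l$. This is \eqref{tight}. Hence $\Sigma_n$ converges in distribution, and the limit has characteristic functional $\exp(u\Psi)$. By the homogeneity in \eqref{homog}, $t_n^{-2/3}S_{t_n}$ converges to the law with characteristic functional $\exp\Psi$, which is strictly $3/2$-stable. An arbitrary density $\rho$ is treated by approximation in ${\mathbb L}^1$. \qed

\section{Extension to a mean flow along a channel.}\label{ext}

We return to the setting of Section \ref{taylor}. The functional $\Psi$ is still that of the fields $\sigma_k$ alone.

\begin{thm}\label{extthm}
Let $X$ solve \eqref{channel}, and let $f$ be a centered H\"older continuous function of $x_d$. For almost every $W$ and every initial density, $t^{-2/3}\int_0^tf(X^d_u)du$ converges in distribution to the law with characteristic function $\lambda\mapsto\exp\Psi(\lambda f)$.
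\end{thm}

\noindent{\it Proof of Theorem \ref{extthm}.} The flow still preserves the volume. Its two-point semigroup $Q_t$ is no longer symmetric, but $Q_t^*$ is the semigroup obtained by changing $U$ into $-U$. Both preserve smooth functions and null marginals, and both are contractions of every ${\mathbb L}^p$.

We check that Proposition \ref{decay} holds for them. Since $L$ commutes with horizontal translations, we may average the weight $w$ of Proposition \ref{hardy} over these translations. We thus assume that $w$ depends only on $x_d$. The drift is antisymmetric, and it annihilates $w_\eps$. So it contributes to neither of the derivatives in \eqref{deriv}, and the proof is unchanged.

Formula \eqref{second} holds with $Q^*_{t/2}$ in the first factor. So \eqref{corr} holds, and with it Step 1 of Section \ref{pftracer}. The process $X^d$ is an autonomous diffusion whose law does not depend on $U$. Hence $q_N(\lambda f)$ does not depend on $U$ either, and \eqref{PsiN} remains true. We conclude as in Step 3, with the single random function $\gamma_1f$. \qed

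\section{Appendix}

\subsection{A Hardy--Poincar\'e inequality for two particles}

Let $\cB$ be the ball of center $x_0$ and radius $\delta$, where $\delta$ is the small number fixed in the proof of Proposition \ref{nash}. Let $\chi\geq0$ be smooth, compactly supported in $\cB$, with integral $1$. By (H1) and (H2), the $\sigma_k$ span $\R^d$ at every point of $D$.

\begin{prop}\label{hardy}
Let $a\in\,]0,3[$. There is a smooth function $w>0$ on $D$ which, near $\partial D$, is the product of $r^{-a}$ and a smooth positive function of $\xi$, and satisfies $Lw\leq-cr^2w$. Moreover, for $F$ smooth on $\overline D\times\overline D$,
\begin{equation}\label{hardyeq}
\iint r(x)^2F^2\leq C\cE(F)+C\iint_{x\in\cB}F^2\, .
\end{equation}
\end{prop}

\noindent{\it Proof of Proposition \ref{hardy}.} For a function $\psi$ on $\partial D$,
$$
L_0(y^{-3}\psi)=y^{-1}\mathsf L^*\psi\, ,\qquad\mathsf L^*=\frac12\sum_k(\tau_k\cdot\nabla-2g_k)(\tau_k\cdot\nabla-3g_k)\, .
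$$
As $\dv\tau_k=-2g_k$, $\mathsf L^*$ is the adjoint of $\mathsf L=\frac12\sum_k(\tau_k\cdot\nabla+g_k)\,\tau_k\cdot\nabla$. By (H3), $\mathsf L$ generates an elliptic diffusion on the compact manifold $\partial D$. Taking an invariant density on each component, we get a smooth $\psi>0$ with $L_0(y^{-3}\psi)=0$. With $\nu=a/3$ and $w=(y^{-3}\psi)^\nu$, (H3) gives
$$
L_0w=-\frac{\nu(1-\nu)}2\,y^2w\sum_k(\tau_k\cdot\nabla\log\psi-3g_k)^2\leq-cy^2w\, .
$$
Put $y=r$, and extend $w$ to a smooth positive function on $D$. By \eqref{wall}, $Lw-L_0w=O(r^3w)$. This proves the first assertion.

The functions $\sigma_k\log w$ are smooth on $\overline D$, and they are $O(r)$. Outside a compact subset $\mathsf K$ of $D$,
$$
-\sum_k\sigma_k^2\log w=-2\frac{Lw}w+\sum_k(\sigma_k\log w)^2\geq cr^2\, .
$$
Choose $h\in C_c^\infty(D)$ with integral $0$, non-negative outside $\cB$, and at least $1$ on $\mathsf K\setminus\cB$. Since $D$ is connected, $h$ is the divergence of a smooth compactly supported field. Write this field as $\sum_kc'_k\sigma_k$, with $c_k'\in C_c^\infty(D)$. Then $\sum_k\sigma_kc'_k=h$. For $A$ large, the functions $c_k=Ac_k'-\sigma_k\log w$ therefore satisfy
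$$
|c_k|\leq Cr\, ,\qquad\sum_k\sigma_kc_k\geq cr^2-C\I_\cB\, .
$$
An integration by parts gives
$$
\sum_k\iint(\sigma_kc_k)(x)F^2=-2\sum_k\iint c_k(x)F\,\tilde\sigma_kF\leq C\Big(\iint r(x)^2F^2\Big)^{1/2}\cE(F)^{1/2}\, ,
$$
and \eqref{hardyeq} follows. \qed

\medskip
Apply \eqref{hardyeq} to $f(x)-\langle f,\chi\rangle$, and use the Poincar\'e inequality on $\cB$. This yields, for $f$ in the domain of $\cE_1$,
\begin{equation}\label{hp1}
\int_Dr^2|f-\langle f,\chi\rangle|^2\leq C\cE_1(f)\, .
\end{equation}
For two particles and null marginals, the error term below only involves configurations in which {\em both} particles are near the wall. These have volume of order $\varrho^2$, instead of $\varrho$ for one particle.

\begin{prop}\label{nash}
There is $\varrho_*>0$ such that, for all $\varrho\leq\varrho_*$ and all $F$ in the domain of $\cE$ with null marginals,
\begin{equation}\label{nasheq}
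\|F\|_2^2\leq C\varrho^{-2}\cE(F)+C\iint_{R\leq\varrho}F^2\, .
\end{equation}
\end{prop}

\noindent{\it Proof of Proposition \ref{nash}.} We first claim that, for $\delta$ small, all $x\in D$, all $x'$ with $|x'-x_0|\leq6\delta$, and all $p,q\in\R^d$,
\begin{equation}\label{frozen}
\sum_k\big(\sigma_k(x)\cdot p+\sigma_k(x')\cdot q\big)^2\geq c\,|x-x'|^2|q|^2\, .
\end{equation}
By compactness, it is enough to check this when $x'$ is close to $x_0$ and $x$ is close to a given point of $\overline D$. If this point is in $D\setminus\{x_0\}$, use (H1). If it is on the wall, \eqref{wall} allows us to write $\sigma_k(x)\cdot p=\tau_k(\xi,r)\cdot p'+g_k(\xi,r)p''$, with $p',p''$ independent of $k$, and we use (H3). If it is $x_0$, set $e=(x'-x)/|x'-x|$ and write
$$
\sigma_k(x)\cdot p+\sigma_k(x')\cdot q=\sigma_k(x)\cdot(p+q)+|x-x'|\big(\nabla\sigma_k(x_0)e+o(1)\big)\cdot q\, .
$$
Then use (H2).

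Next, for any smooth $h$, and uniformly in $x\in D$,
\begin{equation}\label{wp}
\int_\cB|h-\langle h,\chi\rangle|^2dx'\leq C\int_{|x'-x_0|\leq6\delta}|x-x'|^2|\nabla h|^2dx'\, .
\end{equation}
If $|x-x_0|\geq2\delta$, this is the Poincar\'e inequality on $\cB$. Otherwise, let $\eta$ be a cutoff equal to $1$ on $\{|x'-x|\leq3\delta\}$, a set containing $\cB$, and supported in $\{|x'-x|\leq4\delta\}$. The identity $d\int\eta^2h^2=-\int(x'-x)\cdot\nabla(\eta^2h^2)$ bounds $\int_\cB h^2$ by the right-hand side of \eqref{wp} plus $C$ times the integral of $h^2$ on the annulus $\{3\delta\leq|x'-x|\leq4\delta\}$. This annulus is connected, since $d\geq2$. Subtracting from $h$ its mean on the annulus, and using the Poincar\'e inequality there, we get \eqref{wp}.

Let now $F$ be smooth, with arbitrary marginals, and put
$$
\phi_1(x)=\int F(x,x')\chi(x')dx'\, ,\quad\phi_2(x')=\int F(x,x')\chi(x)dx\, ,\quad H=F-\phi_1-\phi_2+\langle\phi_1,\chi\rangle\, .
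$$
By \eqref{frozen} and \eqref{wp},
\begin{equation}\label{local}
\iint_{x'\in\cB}|F-\phi_1(x)|^2\leq C\cE(F)\, .
\end{equation}
Integrating by parts in $x'$, and using $\int\sigma_k\chi=0$, we have
$$
\sigma_k\phi_1(x)=\int\tilde\sigma_kF\,\chi(x')dx'+\int(F-\phi_1(x))\,(\sigma_k\chi)(x')dx'\, .
$$
Hence $\cE_1(\phi_1)\leq C\cE(F)$. The same holds for $\phi_2$, so $\cE(H)\leq C\cE(F)$. The integral of $H$ against $\chi$ in either variable is $0$. Applying \eqref{local} and \eqref{hardyeq} to $H$, in both orders of the variables, we obtain
\begin{equation}\label{hp2}
\iint R^2H^2\leq C\cE(F)\, .
\end{equation}
This extends to the domain of $\cE$ by density.

If $F$ has null marginals, it is orthogonal to $H-F$. So
$$
\|F\|_2^2\leq\|H\|_2^2\leq C\varrho^{-2}\cE(F)+\iint_{R\leq\varrho}H^2\, .
$$
As $\|\phi_i\|_2\leq C\|F\|_2$, we have $\iint_{R\leq\varrho}(H-F)^2\leq C\varrho\|F\|_2^2$. For $\varrho$ small, this term is absorbed by the left-hand side. \qed

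\subsection{Proof of the upper bound \eqref{shell}.}

Let $a\in\,]2,3[$, $t\geq1$ and $\eps=t^{-1/2}$. Let $\vartheta$ be smooth, concave and non-decreasing, with $\vartheta(u)=u$ on $[0,1]$ and $\vartheta$ constant on $[2,\infty[$. Put $w_\eps=\eps^{-a}\vartheta(\eps^aw)$. This function is constant near the wall. By concavity $Lw_\eps\leq(Lw)_+\leq C$, and by direct differentiation $|\Delta w_\eps|\leq C\eps^{-2}w_\eps$. Since $\kappa\leq\kappa_1\eps^4$, it follows that
\begin{equation}\label{weps}
c\,(r\vee\eps)^{-a}\leq w_\eps\leq C(r\vee\eps)^{-a}\, ,\qquad(L+\kappa\Delta)w_\eps\leq C+C\eps^2w_\eps\, .
\end{equation}

\begin{prop}\label{decay}
Let $a\in\,]2,3[$, $t\geq 1$ and $\kappa t^2\leq\kappa_1$. For $F\in{\mathbb L}^2$ with null marginals,
\begin{equation}\label{weighted}
\|Q_tF\|_2^2\leq Ct^{-a/2}\iint r(x)^{-a}F^2\, .
\end{equation}
Moreover, \eqref{shell} holds for all $p\in\,]5/3,\infty[$ and all $t>0$ with $\kappa t^2\leq\kappa_1$.
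\end{prop}

\noindent{\it Proof of Proposition \ref{decay}.} We pass from \eqref{nasheq} to a rate of decay as in Liggett (1991) and R\"ockner and Wang (2001), with a weighted norm in place of the uniform norm. For $u\leq t$, let
$$
\cN(u)=\|Q_uF\|_2^2\, ,\qquad\cJ(u)=\iint w_\eps(x)(Q_uF)^2\, ,\qquad\cJ_*=\sup_{u\leq t}\cJ(u)\, .
$$
The two-point generator acts as $L+\kappa\Delta$ on functions of $x$. Differentiating, and integrating by parts in the Dirichlet form, we get from \eqref{weps}
\begin{equation}\label{deriv}
\cN'\leq-2\cE(Q_uF)\, ,\qquad\cJ'\leq\iint(Q_uF)^2(L+\kappa\Delta)w_\eps\leq C\cN+C\eps^2\cJ\, .
\end{equation}
Since $\eps^2t=1$, Gronwall's lemma gives
\begin{equation}\label{Jstar}
\cJ_*\leq C\Big(\cJ(0)+\int_0^t\cN(u)du\Big)\, .
\end{equation}

For $\eps\leq\varrho\leq\varrho_*$, \eqref{nasheq} and \eqref{weps} imply that $\cN\leq-C_1\varrho^{-2}\cN'+C\varrho^a\cJ_*$. Fix $A\geq1$ such that $2^{a/2}e^{-A/(2C_1)}\leq1/2$. For $A\varrho_*^{-2}\leq u\leq t$, we integrate this inequality on $[u/2,u]$ with $\varrho^2=A/u$. We find
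$$
u^{a/2}\cN(u)\leq\tfrac12\,(u/2)^{a/2}\cN(u/2)+C\cJ_*\, .
$$
For smaller $u$, we use $\cN(u)\leq\cN(0)\leq C\cJ(0)$. Taking the supremum over $u\leq t$ yields
\begin{equation}\label{Nbound}
\cN(u)\leq Cu^{-a/2}\cJ_*\qquad(u\leq t)\, .
\end{equation}
As $a>2$, for any $u_1\geq1$ the integral in \eqref{Jstar} is at most $Cu_1\cJ(0)+Cu_1^{1-a/2}\cJ_*$. Choosing $u_1$ large, we obtain $\cJ_*\leq C\cJ(0)$. Then \eqref{weighted} follows from \eqref{Nbound}.

We now prove \eqref{shell}, which is obvious for $t\leq1$. Let $\mathsf Pf=f-\chi\int f$. The operator $\mathsf P\otimes\mathsf P$ is bounded on every ${\mathbb L}^p$. It produces functions with null marginals, and it fixes such functions. Split $\{\varrho_{j+1}<R\leq\varrho_j\}$ into $E_j$, where $r(x)\geq r(x')$, and its complement $E_j'$. Consider the operator
$$
\mathsf T_jF=Q_t(\mathsf P\otimes\mathsf P)(F\I_{E_j})\, .
$$
Its norms on ${\mathbb L}^1$ and ${\mathbb L}^\infty$ are bounded uniformly in $j$ and $t$. On the support of $(\mathsf P\otimes\mathsf P)(F\I_{E_j})$, either $x\in\cB$ or $r(x)\geq\varrho_{j+1}$. By \eqref{weighted}, the norm of $\mathsf T_j$ on ${\mathbb L}^2$ is thus at most $C\min(1,(t\varrho_j^2)^{-a/4})$. By the Riesz--Thorin theorem, its norm on ${\mathbb L}^p$ is at most
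$$
C\min\big(1,(t\varrho_j^2)^{-b}\big)\, ,\qquad b=\frac a2\min\Big(\frac1p,1-\frac1p\Big)\, .
$$
If $p>5/3$, we have $b>1/p$ for $a$ close enough to $3$. The sets $E_j'$ are treated by exchanging $x$ and $x'$. Summing over $j$ gives \eqref{shell}. \qed

\end{document}
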